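\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[unicode,bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\lc}{\lesssim}
\newcommand{\Coi}{C^\infty_{\mathrm c}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Bochner--Riesz means on the Heisenberg group]{Bochner--Riesz means on the Heisenberg group:\\ a wider range and an obstruction}
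\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectral multiplier theorem for the sub-Laplacian on $\bbH_n$ with the sharp regularity $\alpha>(2n+1)|\frac1p-\frac12|$. M\"uller, Niedorf, Seeger and Stovall proved it for $\max\{p,p'\}\ge 2+\frac{6}{2n-1}$. We prove it for $\max\{p,p'\}\ge q_n$, where $q_1=4$, $q_2=3$ and $q_n=2+\frac{3}{2n}+O(n^{-2})$, and we show that it fails for $\max\{p,p'\}<\frac{4n}{2n-1}$. This determines the exact range on $\bbH_1$. It also shows that the direct analogue of the Euclidean Bochner--Riesz conjecture is false on every $\bbH_n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $J$ be the complex structure on $\R^{2n}$ with $Je_{2j-1}=e_{2j}$. The Heisenberg group $\bbH_n$ is $\R^{2n}\times\R$ with the product
\[
(x,u)(x',u')=(x+x',\,u+u'+\tfrac12\jp{Jx,x'}),
\]
and its sub-Laplacian is
\[
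L=-\sum_{j=1}^{2n}X_j^2,\qquad X_j=\partial_{x_j}+\tfrac12(Jx)_j\partial_u .
\]
We write $d=2n+1$ for the topological dimension and $d_1=2n$ for the horizontal dimension. Fix a nonzero $\eta_\circ\in\Coi((0,\infty))$. Our subject is the inequality
\begin{equation}\label{eq:mult}
\|m(\sqrt L)\|_{L^p\to L^p}\lc\sup_{t>0}\|\eta_\circ\, m(t\,\cdot)\|_{L^2_\alpha}.
\end{equation}

M\"uller and Stein \cite{MSt} and Hebisch \cite{He} proved \eqref{eq:mult} for $\alpha>d/2$ and $1<p<\infty$. For a single $p$, the condition $\alpha\ge d\,|\frac1p-\frac12|$ is necessary \cite{MMN}, and one asks for which $p$ the strict inequality is sufficient. On a compact Riemannian manifold of dimension $d$ it is sufficient when $\max\{p,p'\}>\frac{2(d+1)}{d-1}$, by Seeger and Sogge \cite{SS}. Their proof uses estimates of Stein--Tomas type, and M\"uller \cite{Mu} showed that these fail on $\bbH_n$. The results of Niedorf \cite{Ni} and Singh \cite{Si} on related groups rely on restriction estimates in the centre, and give no sharp exponent with $1<p<\infty$ when the centre is one-dimensional.

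The first sharp result on $\bbH_n$ for such $p$ is due to M\"uller, Niedorf, Seeger and Stovall \cite{MNSS}. They obtained \eqref{eq:mult} for all $\alpha>d\,|\frac1p-\frac12|$ when $\max\{p,p'\}\ge\frac{2(d+1)}{d-2}$, and asked whether this range can be enlarged. To our knowledge it is the best range in the literature. Put
\begin{equation}\label{eq:qn}
q_n=2+\min_{2\le k\le d_1}\max\Big\{\frac{2}{k-1},\,\frac{4}{2d_1-k}\Big\},
\end{equation}
where $k$ runs over integers. This is the exponent of Bourgain and Guth \cite{BG} in dimension $d_1$.

\begin{theorem}\label{thm:mult}
Let $n\ge1$, $1<p<\infty$ and $\max\{p,p'\}\ge q_n$. Then \eqref{eq:mult} holds for every $\alpha>d\,|\frac1p-\frac12|$.
\end{theorem}

The choice $k=n+1$ shows that $q_n\le\frac{2(d+1)}{d-1}$, and the choice $k=n+2$ gives strict inequality for $n\ge3$. So Theorem~\ref{thm:mult} contains the Riemannian range of \cite{SS} for every $n$.

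\begin{corollary}\label{cor:BR}
For $p$ as in Theorem~\ref{thm:mult} and $\nu>d\,|\frac1p-\frac12|-\frac12$, the operators $(1-R^{-2}L)_+^\nu$ and $(1-R^{-1}\sqrt L)_+^\nu$ are bounded on $L^p(\bbH_n)$, uniformly in $R>0$.
\end{corollary}

The Euclidean analogy suggests that these results should persist down to $\max\{p,p'\}=\frac{2d}{d-1}$. They do not.

\begin{theorem}\label{thm:nec}
Let $1<p<\infty$. If \eqref{eq:mult} holds, then
\[
\alpha\ge\tfrac{d+2}{3}\,\big|\tfrac1p-\tfrac12\big|+\tfrac13 .
\]
If $\nu\ge0$ and $(1-L)_+^\nu$ is bounded on $L^p(\bbH_n)$, then $\nu\ge\frac{d+2}{3}|\frac1p-\frac12|-\frac16$.
\end{theorem}

The first bound exceeds $d\,|\frac1p-\frac12|$ exactly when $\max\{p,p'\}<\frac{2d_1}{d_1-1}$. The second exceeds the Euclidean index $\max\{d\,|\frac1p-\frac12|-\frac12,0\}$ when $\frac1{2(d+2)}<|\frac1p-\frac12|<\frac1{2(d-1)}$. The thresholds for $\max\{p,p'\}$ compare as follows.
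\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|cccc|c}
n&1&2&3&4&\text{large }n\\ \hline
\text{sufficient, by \cite{MNSS}}&8&4&16/5&20/7&\approx2+3/n\\
\text{sufficient, by Theorem \ref{thm:mult}}&4&3&18/7&12/5&\approx2+3/(2n)\\
\text{necessary, by Theorem \ref{thm:nec}}&4&8/3&12/5&16/7&\approx2+1/n
\end{array}
\]

\begin{corollary}
On $\bbH_1$, with $1<p<\infty$, inequality \eqref{eq:mult} holds for all $\alpha>3|\frac1p-\frac12|$ if and only if $p\le\frac43$ or $p\ge4$.
\end{corollary}

As in \cite{MNSS}, the multiplier theorem comes from a square function estimate for the wave group. Set $\nu(q)=d(\frac12-\frac1q)-\frac12$.

\begin{theorem}\label{thm:square}
Let $q_n\le q<\infty$, $\beta\in\Coi((0,\infty))$ and $\eps>0$. Then for $\la\ge1$,
\[
\Big\|\Big(\int_{-1}^1\big|e^{it\sqrt L}\beta(\tfrac{\sqrt L}{\la})f\big|^2dt\Big)^{\frac12}\Big\|_q\lc\la^{\nu(q)+\eps}\|f\|_q .
\]
\end{theorem}

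\subsubsection*{On the method}
The characteristic surfaces of $L$ are cylinders, and their flat direction turns along each geodesic. We run the broad--narrow argument of \cite{BG}, with the decoupling theorem of Bourgain and Demeter \cite{BD} in the curved directions and trivial decoupling in the flat one. The cost of the latter is recovered because a geodesic tube is thin in the central variable as well. The result is Theorem~\ref{thm:beam}, an estimate for superpositions of Hilbert space valued beams whose mass does not concentrate in tubes.

This covers geodesics that make a bounded number of turns. For geodesics with $T$ turns we use the periodicity of the twisted Laplacian to show that the concentration of mass grows by at most a factor $T$. That loss is affordable precisely for $q\ge\frac{2d_1}{d_1-1}$.

Several ideas are borrowed. The decomposition by the number of turns goes back to M\"uller and Seeger \cite{MSe}. Vector-valued forms of the multilinear theorem of Bennett, Carbery and Tao \cite{BCT} were applied to Euclidean square functions by Lee \cite{Lee}. We prove the form we need by iterating the Loomis--Whitney inequality, following Guth \cite{Gu}. Our rescaling is modelled on the one in \cite{GHI}, and our hypothesis on the mass resembles the wave packet density of Gan and Wu \cite{GW}. Theorem~\ref{thm:nec} has a counterpart for the Hermite operator, found by Lee and Ryu \cite{LR}. No estimate from \cite{MNSS} is used.

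\subsubsection*{Plan of the paper}
Section~\ref{sec:conseq} deduces Theorem~\ref{thm:mult} from Theorem~\ref{thm:square}. Section~\ref{sec:loc} reduces the latter to a local statement. Sections~\ref{sec:beams} and~\ref{sec:long} derive that statement from Theorem~\ref{thm:beam}, which is proved in Sections~\ref{sec:BG} and~\ref{sec:ML}. Section~\ref{sec:nec} proves Theorem~\ref{thm:nec} and does not depend on the positive results.

\subsection*{Remaining questions}
For $n\ge2$ we do not know what happens between $\frac{2d_1}{d_1-1}$ and $q_n$. Only Theorem~\ref{thm:beam} would have to be improved there. On $\bbH_1$ the critical Bochner--Riesz index for $\frac43<p<4$ is also open. It is at least $\frac53|\frac1p-\frac12|-\frac16$, and by interpolation at most $|\frac1p-\frac12|$. Finally, the square function estimate of \cite{MNSS} has no loss $\la^\eps$ in its smaller range, and we have not removed that loss from Theorem~\ref{thm:square}.

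\section{From the square function to multipliers}\label{sec:conseq}

We use the following special case of a theorem of Chen, Ouhabaz, Sikora and Yan \cite[Thm.~I.19]{COSY}; see \cite{Se} for the Euclidean version. Let $q>2$ and $\alpha_0>\frac12$, and suppose that
\begin{equation}\label{eq:compact}
\|m(\sqrt L)\|_{q\to q}\lc\|m\|_{L^2_{\alpha_0}}\quad\text{whenever }\supp m\subset[\tfrac14,4].
\end{equation}
Then \eqref{eq:mult} holds for $\alpha>\alpha_0$ and $q'<p<q$.

\begin{proof}[Proof of Theorem~\ref{thm:mult} and Corollary~\ref{cor:BR}]
Let $q\ge q_n$, and let $\beta=1$ on $[\frac14,4]$. For $m$ as in \eqref{eq:compact},
\[
m(\sqrt L)=\frac1{2\pi}\int\widehat m(t)e^{it\sqrt L}\beta(\sqrt L)\,dt.
\]
By Cauchy--Schwarz, a dilation and Theorem~\ref{thm:square}, the part with $1+|t|\sim\la$ has $L^q$ operator norm $O(\la^{-\alpha_0+\frac12+\nu(q)+\eps}\|m\|_{L^2_{\alpha_0}})$. Summing over dyadic $\la$ gives \eqref{eq:compact} for every $\alpha_0>d(\frac12-\frac1q)$, and this number exceeds $\frac12$. Now take $q$ slightly larger than $\max\{p,p'\}$. The corollary follows because the right side of \eqref{eq:mult} is finite for its multipliers when $\alpha<\nu+\frac12$.
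\end{proof}

\section{A spectral decomposition and localizations}\label{sec:loc}

Let $U=-i\partial_u$. The joint spectrum of $(L,U)$ is the closure of the set of points $((2j+n)|\mu|,\mu)$ with $j=0,1,\dots$ and $\mu\ne0$; see \cite{Th}. Write $\|z\|$ for the Carnot--Carath\'eodory distance from $z$ to the origin.

By Hulanicki's theorem \cite{Hu}, $G(L)$ has a Schwartz kernel $K$ if $G\in\Coi$. Moreover $\int(1+\|z\|)|K|\lc\|G\|_{C^{M_0}}$ for some $M_0$, if $G$ has support in a fixed compact set. The same bound holds for joint multipliers $G(L,U)$, by Fourier inversion in the second variable, since $e^{ivU}$ is a central translation. Let $0<h\lc1$. We call $G(h^2L,h^2U)$ \emph{tame} if $G$ has fixed compact support and $\|G\|_{C^{M_0}}\lc h^{-C}$. Its kernel then satisfies $\int(1+\|z\|)|K|\lc h^{-C}$.

\subsection{Reduction to short time windows}

\begin{proposition}\label{prop:window}
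Let $q_n\le q<\infty$, $\beta\in\Coi((0,\infty))$ and $\chi\in\Coi(\R)$. There is $c_0>0$ with the following property. Let $\eps,A_0>0$, $0<h\le1$, $1\le T\le h^{-A_0}$ and $|t_0|\le T$. Assume that $T=1$ or $0\notin\supp\chi$, and put
\[
\cT=e^{it_0\sqrt L}\beta(h\sqrt L)\chi(hU),\qquad \mathcal Af=\Big(\int_{-c_0}^{c_0}|e^{it\sqrt L}\cT f|^2dt\Big)^{\frac12}.
\]
Then $\|\mathcal Af\|_q\lc T^{\frac12-\frac1q}h^{-\nu(q)-\eps}\|f\|_q$, uniformly in $h$, $T$ and $t_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:square}, given Proposition~\ref{prop:window}]
Insert a dyadic partition of unity with terms $\chi(U/(T\la))$, $T=1,2,4,\dots$. Here $\chi$ is one fixed function for $T=1$, and another, vanishing near $0$, for $T>1$. Only $T\lc\la$ contribute. Put $h=T/\la$. After a dilation, the square function of the term with index $T$ becomes
\[
\Big(\frac1T\int_{-T}^T|e^{it\sqrt L}\beta(h\sqrt L)\chi(hU)f|^2dt\Big)^{\frac12}.
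\]
Since $q\ge q_n\ge\frac{2d_1}{d_1-1}$, we have $\frac12-\frac1q\le\nu(q)$.

If $T\le\la^{1-\eps}$, then $T\le h^{-1/\eps}$. Cover $[-T,T]$ by $O(T)$ windows. Minkowski's inequality and Proposition~\ref{prop:window} give the bound $T^{\frac12-\frac1q}h^{-\nu(q)-\eps}\le\la^{\nu(q)+\eps}$.

If $T>\la^{1-\eps}$, take $\vartheta\in\Coi((-1,1))$ with $\vartheta(0)=1$, and $\tilde\chi\in\Coi(\R\setminus\{0\})$ equal to $1$ on $\supp\chi$. The operator at time $t$ equals $\sum_{j\lc1/h}m_j(U)\Pi_j$, where
\[
m_j(\mu)=e^{it\sqrt{(2j+n)|\mu|}}\,\tilde\chi(h\mu),\qquad
\Pi_j=\vartheta\big(\tfrac L{|U|}-2j-n\big)\beta(h\sqrt L)\chi(hU).
\]
Each $\Pi_j$ is tame. The function $m_j(\cdot/h)$ has fixed support and derivative $O(T/h)$, so its Fourier transform has $L^1$ norm $O((T/h)^{1/2})$. Interpolation with $L^2$ gives $\|m_j(U)\|_{q\to q}\lc(T/h)^{\frac12-\frac1q}$. The resulting bound is $h^{-C}T^{\frac12-\frac1q}\lc\la^{\nu(q)+C\eps}$. Now sum over the $O(\log2\la)$ values of $T$.
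\end{proof}

From here to the end of Section~\ref{sec:ML}, $0<\eps<\frac1{100}$ is fixed and $h$ is small. We choose powers of two
\[
N\sim h^{-\eps^2},\qquad \delta\sim h^{\eps}.
\]
The letter $M$ denotes an arbitrarily large number, and terms of size $O(h^M)$ are called negligible. In expressions $N^C$, $\delta^{-C}$ and $h^{-C\eps}$, the constant $C$ depends only on $n$ and $q$. It therefore suffices to prove estimates with a loss $h^{-C\eps}$.

\subsection{Passing to the Schr\"odinger group}
Put $\Lambda=h^2L$ and $g=\cT f$. Let $I\subset(0,\infty)$ be a compact interval with $\supp\beta$ in its interior, and let $\cH=L^2(I,d\tau)$. For $\cH$-valued functions, $|\cdot|$ is the norm of $\cH$. Let $\tilde\beta\in\Coi(I)$ equal $1$ on $\supp\beta$, and put $\mathcal B=\tilde\beta(h\sqrt L)$. This operator has norm $O(1)$ on $L^q$, and norm $O(h^{-C})$ from $L^2$ to $L^q$.

Take $\chi_1\in\Coi((-2C_1c_0,2C_1c_0))$ equal to $1$ on $[-C_1c_0,C_1c_0]$, where $C_1$ is large depending on $I$. Define
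\[
Ev(z)(\tau)=h^{-\frac12}\int\chi_1(t)\,e^{it\tau^2/h}\,e^{-it\Lambda/h}v(z)\,dt .
\]
By Plancherel's theorem, $E:L^2\to L^2(\cH)$ is uniformly bounded. We claim that
\begin{equation}\label{eq:toE}
\|\mathcal Af\|_q\lc\|\mathcal BEg\|_q+h^M\|f\|_2 .
\end{equation}
Let $a$ be a unit vector in $L^2([-c_0,c_0])$. Then $\int a(t)e^{it\sqrt L}g\,dt=m_a(\Lambda)g$, where
\[
m_a(\sigma)=\tilde\beta(\sqrt\sigma)\int a(t)e^{it\sqrt\sigma/h}dt,\qquad\|m_a\|_2\lc h^{\frac12}.
\]
Write $m_a(\sigma)=\int\tilde a(t)e^{-it\sigma/h}dt$. Integration by parts gives $|\tilde a(t)|\lc h^M\jp t^{-2}$ for $|t|\ge C_1c_0$. The contribution of $\chi_1\tilde a$ is $\pi^{-1}h^{-1/2}\int m_a(\tau^2)Eg(\tau)\tau\,d\tau$, which is $O(|Eg|)$. The supremum over $a$ gives
\[
\mathcal Af\lc|Eg|+h^M\int\jp t^{-2}|e^{-it\Lambda/h}g|\,dt .
\]
Since $g=\mathcal Bg$, this proves \eqref{eq:toE}.

\subsection{Localization in space}

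\begin{proposition}\label{prop:local}
Let $\chi_0$ range over a bounded set of real functions in $\Coi(\{|z|<c_0\})$, and let $f\in L^2\cap L^\infty$. Then $E(\chi_0g)=F+\mathcal E$, where $\|\mathcal E\|_2\lc h^M\|f\|_2$, the function $F$ is supported in a fixed ball, and
\[
\|F\|_q^q\lc h^{-q\nu(q)-C\eps}\big(T\|f\|_\infty^2+h^M\|f\|_2^2\big)^{\frac q2-1}\|\chi_0g\|_2^2 .
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:window}, given Proposition~\ref{prop:local}]
The operators $e^{it\sqrt L}\cT$, $|t|\le c_0$, are tame. Let $R$ be a large power of $1/h$. Truncating their kernels to $\|z\|\le R$ changes the operator norm of $\mathcal A$ by $O(1)$, and the truncated operators act locally at scale $R$. By left invariance we may thus assume that $f$ is supported in $\{\|z\|\le R\}$. Then $\|f\|_2\lc h^{-C}\min\{\|f\|_q,\|f\|_\infty\}$.

Take a partition of unity $\{\chi_j\}$ made of left translates, by a separated set of points, of functions $\chi_0$ as above. Only $O(h^{-C})$ of the supports meet $\{\|z\|\le2R\}$. The others together contribute $O(\|f\|_q)$ to $\|\mathcal BEg\|_q$, because $\cT$ and $\mathcal BE(\cdot)(\tau)$ are tame and $R$ is large. To each remaining term apply Proposition~\ref{prop:local}, after a left translation. The main terms have boundedly overlapping supports, and $\sum_j\|\chi_jg\|_2^2\lc\|f\|_2^2$. With \eqref{eq:toE} we get
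\[
\|\mathcal Af\|_q\lc T^{\frac12-\frac1q}h^{-\nu(q)-C\eps}\|f\|_\infty^{1-\frac2q}\|f\|_2^{\frac2q}+\|f\|_q .
\]
Normalize $\|f\|_q=1$, and let $C'$ be large. The parts of $f$ where $|f|\le h^{C'}$ or $|f|\ge h^{-C'}$ have $L^2$ norm at most a high power of $h$. They are handled by the bound $\|\mathcal Af\|_q\lc h^{-C}\|f\|_2$. The rest splits into $O(\log\frac1h)$ dyadic level sets, and on each of these $\|f\|_\infty^{1-2/q}\|f\|_2^{2/q}\sim\|f\|_q$.
\end{proof}

\section{Wave packets and beams}\label{sec:beams}

\subsection{The key estimate}
Write $z=(s,y)\in\R\times\R^{d_1}$, with dual variable $\zeta=(\xi_1,\eta)$. Let $\sfp(s,y,\eta)$ be real and smooth on an open set, and let $\cR\subset\R^{2d_1}$ be compact. For $\ga\in\cR$, let the \emph{ray} $(y_\ga(s),\eta_\ga(s))$ solve
\[
\dot y=-\sfp_\eta,\qquad\dot\eta=\sfp_y,\qquad(y,\eta)(0)=\ga .
\]
Assume that the rays exist for $|s|\le s_0$, and that along them
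\begin{equation}\label{eq:curv}
\sfp_{\eta\eta}=-A^{\mathsf T}A,\quad\text{with $A$ a $(d_1-1)\times d_1$ matrix with singular values $\sim1$.}
\end{equation}
Define $\psi_\ga(s,y)=\ell_\ga(s)+\eta_\ga(s)\cdot(y-y_\ga(s))$, where $\dot\ell_\ga=\sfp+\eta_\ga\cdot\dot y_\ga$ and $\ell_\ga(0)=0$. Up to an additive constant, $\psi_\ga$ is characterized by
\begin{equation}\label{eq:psi}
\nabla_y\psi_\ga=\eta_\ga,\qquad\partial_s\psi_\ga=\sfp(s,y_\ga,\eta_\ga)+\sfp_y(s,y_\ga,\eta_\ga)\cdot(y-y_\ga).
\end{equation}
A \emph{beam} of size $c_\ga$ is an $\cH$-valued function
\[
\Phi_\ga(z)(\tau)=h^{-\frac{d_1}4}e^{i\tau\psi_\ga(z)/h}\,a_\ga\Big(s,\frac{y-y_\ga(s)}{\sqrt h}\Big)(\tau).
\]
Here $a_\ga(s,Y)\in\cH$ is supported where $|s|\le s_0/2$ and $|Y|\lc N$, and its derivatives of order $j$ have norm at most $C_jc_\ga$. For a measurable family of beams and $\Omega\subset\R^{2d_1}$, put
\[
F_\Omega=\int_{\Omega\cap\cR}\Phi_\ga\,\frac{d\ga}{h^{d_1}},\qquad\fm(\Omega)=\int_{\Omega\cap\cR}c_\ga^2\,\frac{d\ga}{h^{d_1}} .
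\]

\begin{theorem}\label{thm:beam}
Let $q_n\le q<\infty$. Suppose that $\fm(\Omega)\le\Delta\theta^{d_1}$ for every cube $\Omega$ of side $\theta\in[\sqrt h,1]$. Then
\[
\|F_\cR\|_q^q\lc h^{-q\nu(q)-C\eps}\Delta^{\frac q2-1}\fm(\cR).
\]
\end{theorem}

In the rest of this section we write $E(\chi_0g)$ as a superposition of beams.

\subsection{Wave packets}
The operator $\Lambda$ is the semiclassical Weyl quantization of
\[
H=|P|^2,\qquad P=\xi+\tfrac\mu2Jx,\qquad\zeta=(\xi,\mu).
\]
Let $\rho(t)=(z(t),\zeta(t))$ be the Hamiltonian flow of $H$ starting at $\rho=(z_0,\zeta_0)$. Along it $\mu$ is constant, $\dot x=2P$ and $\dot P=2\mu JP$. Set
\[
\phi_\rho[a](z)=h^{-\frac d4}e^{i\zeta_0\cdot(z-z_0)/h}a\Big(\frac{z-z_0}{\sqrt h}\Big).
\]
Fix a radial $\varphi\in\Coi(\R^d)$ with $\|\varphi\|_2=1$, and let $\phi_\rho=\phi_\rho[\varphi]$ and $d\rho=(2\pi h)^{-d}dz_0\,d\zeta_0$. Then $v\mapsto\jp{v,\phi_\rho}$ is an isometry into $L^2(d\rho)$, and $v=\int\jp{v,\phi_\rho}\phi_\rho\,d\rho$. The next lemma is standard; compare \cite{CR}.

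\begin{lemma}\label{lem:packet}
Let $|z_0|\lc1$, and let $a$ range over a bounded subset of $\Coi$.

\textup{(i)} For every $j\ge0$,
\[
\|(hU-\mu_0)^j\phi_\rho[a]\|_2\lc h^{\frac j2},\qquad
\|(\Lambda-H(\rho))^j\phi_\rho[a]\|_2\lc(\sqrt h\jp{\zeta_0}\jp{\mu_0})^j.
\]

\textup{(ii)} For $|\zeta_0|+|t|\lc1$,
\[
e^{-it\Lambda/h}\phi_\rho[a]=e^{itH(\rho)/h}\phi_{\rho(t)}[a_t]+O_{L^2}(h^M).
\]
Here $a_t$ is supported in the ball of radius $N$, and $a_t$ and its $t$-derivatives are bounded in the Schwartz class.
\end{lemma}

\begin{proof}
On the profile $a(Z)$, the operator $\Lambda$ acts as the Weyl quantization of the polynomial $H(z_0+\sqrt hZ,\zeta_0+\sqrt hD_Z)$. In particular $-ihX_j$ acts as $P_j(\rho)$ plus $\sqrt h\jp{\mu_0}$ times a differential operator with bounded polynomial coefficients. Likewise $hU$ acts as $\mu_0+\sqrt hD_{Z_d}$. This gives (i).

For (ii), insert the ansatz into the Schr\"odinger equation. The terms of order $1$ and $\sqrt h$ cancel, by Hamilton's equations and the identity $\zeta\cdot\dot z=2H$. What remains is
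\[
i\partial_ta_t=(Q_2(t)+\sqrt h\,Q_3(t)+hQ_4(t))a_t,
\]
where $Q_j(t)$ is the Weyl quantization of a real polynomial of degree $j$. The propagator of $Q_2$ is metaplectic, so it preserves the Schwartz class. We can therefore solve the equation to any finite order in $\sqrt h$. Duhamel's formula bounds the error, and cutting off the profile at radius $N$ adds a negligible term.
\end{proof}

Put $c(\rho)=\jp{\chi_0g,\phi_\rho}=\jp{f,\cT^*(\chi_0\phi_\rho)}$, and note that $\chi_0\phi_\rho=\phi_\rho[a]$ with $a$ as in the lemma. Choose $C_2$ with $\supp\chi\subset(-C_2,C_2)$, and let
\[
\Gamma=\{\rho:\ |z_0|\le2c_0,\ \sqrt{H(\rho)}\in I,\ |\mu_0|\le C_2\}.
\]
We have $c(\rho)=0$ for $|z_0|>2c_0$. At the other points outside $\Gamma$, Lemma~\ref{lem:packet}(i) gives $|c(\rho)|\lc(h/\jp{\zeta_0})^M\|f\|_2$. Indeed, use the bound for $\Lambda$ if $|\xi_0|\gg\jp{\mu_0}^2$. Otherwise use the bound for $hU$ if $|\mu_0|>C_2$, and the bound for $\Lambda$ if $|\mu_0|\le C_2$. Thus $\chi_0g=\int_\Gamma c(\rho)\phi_\rho\,d\rho+O_{L^2}(h^M\|f\|_2)$.

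Split $\Gamma$ into finitely many pieces according to the direction of $P$. Unitary rotations of $x$ commute with $L$ and $U$, and permute the $\phi_\rho$. So it suffices to treat the piece where $|P/|P|-e_1|\le\frac1{10}$, which we again call $\Gamma$.

\subsection{From packets to beams}
Let $s=x_1$ and $y=(x_2,\dots,x_{d_1},u)$. We can fix $s_0$, and then $c_0\ll s_0$, so that every trajectory from $\Gamma$ is a graph over $|s|\le s_0$ on which $P_1\ge|P|/2$, and so that $|x_1(t)|\le s_0/4$ for $t\in\supp\chi_1$. Where $P_1>0$, the equation $H=1$ reads
\[
\xi_1=\sfp(s,y,\eta):=\tfrac\mu2x_2+(1-|P'|^2)^{\frac12},\qquad P'=(P_2,\dots,P_{d_1}).
\]
Since $P'$ is a surjective linear function of $\eta$, condition \eqref{eq:curv} holds. The trajectories in $\{H=1\}$ are the rays of $\sfp$, and $\ell_\ga$ is the arc length of their projections to the $x$-space.

For $\rho\in\Gamma$ let $\tau_0=\sqrt{H(\rho)}$. The point $(z_0,\zeta_0/\tau_0)$ lies on a unique ray $\ga=\ga(\rho)$, at some arc length $\ell$. The map $\rho\mapsto(\ga,\ell,\tau_0)$ is a diffeomorphism near $\Gamma$. Let $\cR=\ga(\Gamma)$.

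\begin{lemma}\label{lem:beam}
For $\rho\in\Gamma$, up to a negligible error in $L^2(\cH)$,
\[
E\phi_\rho(z)(\tau)=h^{-\frac d4}e^{i\tau(\psi_\ga(z)-\ell)/h}\,W_\rho\Big(s,\frac{y-y_\ga(s)}{\sqrt h},\frac{\tau-\tau_0}{\sqrt h}\Big).
\]
The functions $W_\rho(s,Y,\varkappa)$ are bounded in the Schwartz class, and are supported where $|s|\le s_0/2$ and $|Y|\lc N$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:packet}(ii), $E\phi_\rho$ is, up to a negligible error,
\[
h^{-\frac12-\frac d4}\int\chi_1(t)e^{i\Theta(t)/h}a_t\Big(\frac{z-z(t)}{\sqrt h}\Big)dt,\qquad
\Theta(t)=t(\tau^2+\tau_0^2)+\zeta(t)\cdot(z-z(t)).
\]
Let $t_s$ be the time at which $x_1(t)=s$. Substitute $y=y_\ga(s)+\sqrt hY$ and $t=t_s+\sqrt h\,\varsigma$. Then
\[
Z:=\frac{z-z(t)}{\sqrt h}=(0,Y)-\int_0^\varsigma\dot z(t_s+\sqrt h\,\varsigma')\,d\varsigma' .
\]
Since $\dot x_1\sim1$, we have $|Z|\sim|Y|+|\varsigma|$. From $\Theta'(t)=\tau^2-\tau_0^2+\dot\zeta(t)\cdot(z-z(t))$ we get
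\[
\Theta(t)=\Theta(t_s)+\sqrt h\,\varsigma(\tau^2-\tau_0^2)+h\,\Theta_1(s,Y,\varsigma),
\]
with $\Theta_1$ real. All derivatives of $Z$ and $\Theta_1$ in $(s,Y,\varsigma)$ are polynomially bounded. Hence the $\varsigma$-integral is $e^{i\Theta(t_s)/h}$ times a Schwartz function of $(s,Y,(\tau^2-\tau_0^2)/\sqrt h)$. Finally $2\tau_0t_s=\ell_\ga(s)-\ell$, and therefore
\[
\Theta(t_s)=\tau(\psi_\ga(z)-\ell)+h\big(t_s\varkappa^2-\varkappa\,\eta_\ga(s)\cdot Y\big),\qquad\varkappa=\frac{\tau-\tau_0}{\sqrt h}.
\]
The last term goes into $W_\rho$, together with a cutoff in $\tau\in(0,\infty)$ equal to $1$ on $I$. The support properties come from those of $a_t$ and $\chi_1$.
\end{proof}

Now integrate against $c(\rho)\,d\rho$, first in $(\ell,\tau_0)$. For fixed $\ga,s,Y$, consider the functions
\[
\tau\mapsto h^{-\frac14}e^{-i\tau\ell/h}\,W_\rho\Big(s,Y,\frac{\tau-\tau_0}{\sqrt h}\Big).
\]
Their inner products in $L^2(\R)$ decay rapidly in $(|\ell-\ell'|+|\tau_0-\tau_0'|)/\sqrt h$. The same is true after differentiation in $(s,Y)$. By Schur's test, the integral in $(\ell,\tau_0)$ gives a beam of size $c_\ga$, where $c_\ga^2=h^{-1}\iint|c\,1_\Gamma|^2\,d\ell\,d\tau_0$. Thus $\int_\Gamma c(\rho)E\phi_\rho\,d\rho=F_\cR+O_{L^2}(h^M\|f\|_2)$, and
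\begin{equation}\label{eq:mass}
\fm(\Omega)\sim\int_{\{\rho\in\Gamma:\,\ga(\rho)\in\Omega\}}|c(\rho)|^2d\rho\le\|\chi_0g\|_2^2 .
\end{equation}

\section{Concentration of mass after many turns}\label{sec:long}

Together with \eqref{eq:mass} and Theorem~\ref{thm:beam}, the next lemma proves Proposition~\ref{prop:local}.

\begin{lemma}\label{lem:density}
For every cube $\Omega$ of side $\theta\in[\sqrt h,1]$,
\[
\fm(\Omega)\lc T(N\theta)^{d_1}\|f\|_\infty^2+h^M\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
We construct a set $S$ with $|S|\lc T(N\theta)^{d_1}$, such that $\cT^*(\chi_0\phi_\rho)$ is negligible in $L^2(\bbH_n\setminus S)$ whenever $\rho\in\Gamma$ and $\ga(\rho)\in\Omega$. For such $\rho$ we then have
\[
c(\rho)=\jp{\chi_0\cT(1_Sf),\phi_\rho}+O(h^M\|f\|_2).
\]
The lemma follows from the isometry property and the bound $\|1_Sf\|_2^2\le|S|\,\|f\|_\infty^2$.

Let $r=N\sqrt h$ and $\kappa=\mu_0/\tau_0$. Note that $\kappa$ is the last coordinate of $\ga(\rho)$. Take $\vartheta\in\Coi((-2,2))$ equal to $1$ on $[-1,1]$, and put
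\[
G(\sigma,\mu)=\overline{\beta(\sqrt\sigma)\chi(\mu)}\,\vartheta\Big(\frac{\sigma-\tau_0^2}r\Big)\vartheta\Big(\frac{\mu-\mu_0}r\Big).
\]
By Lemma~\ref{lem:packet}(i), we may replace $\cT^*$ by $e^{-it_0\sqrt\Lambda/h}G(\Lambda,hU)$. Write
\[
e^{-it_0\sqrt\sigma/h}\,\vartheta\Big(\frac{\sigma-\tau_0^2}{4r}\Big)=\int K(t)e^{-it\sigma/h}dt .
\]
We have $|K|\lc h^{-1}$. Integration by parts shows that $K$ is negligible in $L^1$ outside the interval
\begin{equation}\label{eq:trange}
|t-t_0/(2\tau_0)|\lc Tr,
\end{equation}
since each step gains $h/(Tr^2)\le N^{-2}$. It remains to study $e^{-it\Lambda/h}G(\Lambda,hU)$ for these $t$.

Suppose first that $0\notin\supp\chi$. We may assume $|\kappa|\sim1$, since otherwise $G=0$. On the joint spectrum of $(\Lambda,hU)$, the quotient $\sigma/(h\mu)$ is an integer. Choose $\vartheta_1\in\Coi((-1,1))$ with $\sum_{l\in\Z}\vartheta_1(\cdot-l)=1$. Then $e^{-it\Lambda/h}G(\Lambda,hU)=\sum_lG_l(\Lambda,hU)$, where
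\[
G_l(\sigma,\mu)=\vartheta_1\Big(\frac{t\mu}{2\pi}-l\Big)G(\sigma,\mu)\,e^{-i(t-2\pi l/\mu)\sigma/h}.
\]
By \eqref{eq:trange}, only $l=t_0\kappa/(4\pi)+O(1+Tr)$ occur. In particular $|l|\lc T$. Write
\[
G_l(\sigma,\mu)=\iint K_l(t',v)e^{-i(t'\sigma+v\mu)/h}dt'dv .
\]
The phase in the integral defining $K_l$ has derivatives
\[
t'-(t-2\pi l/\mu)=t'+O(1)\quad\text{in }\sigma,\qquad v-\frac{2\pi l\sigma}{\mu^2}=v-\frac{2\pi l}{\kappa^2}+O(Tr)\quad\text{in }\mu .
\]
It is linear in $\sigma$, and its higher derivatives in $\mu$ are $O(T)$. The amplitude varies at scale $r$ in $\sigma$, and at scale $\min\{r,1/T\}$ in $\mu$. Integrating by parts in either variable, we find that $K_l$ is negligible in $L^1$ outside the set
\begin{equation}\label{eq:vrange}
|t'|\lc1,\qquad|v-2\pi l/\kappa^2|\lc Tr .
\end{equation}
Here each step gains at least $N^{-1}$, and we use $T\le h^{-A_0}$. If instead $T=1$, then $|t|\lc1$. In that case we use the single term $G_0=Ge^{-it\sigma/h}$, whose transform is negligible unless $|t'|\lc1$ and $|v|\lc r$.

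For the $\rho$ under consideration, $\kappa$ stays within $O(\theta)$ of a fixed value $\kappa_*$. So in the first case the numbers $v$ in \eqref{eq:vrange} belong to
\[
V=\big\{v:\ |v-2\pi l/\kappa_*^2|\lc TN\theta\ \text{ for some }l\in\Z\text{ with }|l-t_0\kappa_*/(4\pi)|\lc1+TN\theta\big\}.
\]
If $TN\theta\le1$, there are $O(1)$ values of $l$. If $TN\theta>1$, then $V$ lies in one interval of length $O(TN\theta)$. Either way, $V$ is covered by $O(1)$ intervals of length $O(TN\theta)$. In the case $T=1$ we let $V=\{|v|\lc N\theta\}$.

Up to a negligible error, $\cT^*(\chi_0\phi_\rho)$ is now an integral of the functions
\[
e^{-ivU}e^{-it'\Lambda/h}(\chi_0\phi_\rho),\qquad|t'|\lc1,\quad v\in V,
\]
against a measure of total variation $O(h^{-C})$. By Lemma~\ref{lem:packet}(ii), each of them is negligible outside the ball of radius $r$ about $z(t')+(0,v)$. Since $H$ is homogeneous in $\zeta$ and its flow is Lipschitz for bounded times, all the points $z(t')$ lie within $O(\theta)$ of a single curve of length $O(1)$. Let $S$ be the union of the vertical translates, by elements of $V$, of the $O(N\theta)$-neighbourhood of this curve. Covering the curve by balls of radius $N\theta$ gives
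\[
|S|\lc(N\theta)^{-1}(N\theta)^{d_1}\,TN\theta=T(N\theta)^{d_1}.\qedhere
\]
\end{proof}

\section{Proof of the estimate for beams}\label{sec:BG}

Put $b=\frac q2-1$, so that $q\nu(q)=d_1b-1$. For fixed $z$, the rays with $\Phi_\ga(z)\ne0$ have measure $O(N^Ch^{-d_1/2})$ with respect to $h^{-d_1}d\ga$. By Cauchy--Schwarz,
\begin{equation}\label{eq:sup}
\|F_\Omega\|_\infty^2\lc N^Ch^{-d_1}\fm(\Omega).
\end{equation}
As $\fm(\cR)\lc\Delta$, it suffices to prove Theorem~\ref{thm:beam} for $q=q_n$. Let $k$ attain the minimum in \eqref{eq:qn}. Then
\begin{equation}\label{eq:b}
b\ge\frac1{k-1},\qquad(2d_1-k)\,b\ge2,\qquad(k-2)\,b\le2 .
\end{equation}
At the cost of a factor $N^C$, split $I$ into intervals of length $\ll N^{-2}$. After replacing $h$ by a comparable number, we may assume that $\tau\in[1,1+N^{-2}]$.

\subsection{Rescaling and iteration}
Let $\Omega$ be a dyadic cube of side $\theta=N^{-j}$, $j\ge2$, that meets $\cR$. Fix $\ga_0\in\Omega\cap\cR$, and write $X_0(s)=(y_{\ga_0}(s),\eta_{\ga_0}(s))$. With $\nabla$ acting on $(y,\eta)$, put
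\begin{gather*}
\hbar=h/\theta^2,\qquad
\tilde\sfp(s,X)=\theta^{-2}\big[\sfp(s,X_0+\theta X)-\sfp(s,X_0)-\theta\nabla\sfp(s,X_0)\cdot X\big],\\
\tilde\Phi_\ga(s,Y)(\tau)=\theta^{\frac{d_1}2}\big(e^{-i\tau\psi_{\ga_0}/h}\Phi_\ga\big)(s,y_{\ga_0}(s)+\theta Y)(\tau).
\end{gather*}
For $\ga\in\Omega\cap\cR$, the curve $\theta^{-1}((y_\ga,\eta_\ga)-X_0)$ is a bounded ray of $\tilde\sfp$. The function
\[
\theta^{-2}(\psi_\ga-\psi_{\ga_0})(s,y_{\ga_0}(s)+\theta Y)
\]
satisfies \eqref{eq:psi} for this ray and $\tilde\sfp$, as one checks by differentiating. Hence $\tilde\Phi_\ga$ is a beam of size $c_\ga$ for $\tilde\sfp$, with $\hbar$ in place of $h$. The measure $h^{-d_1}d\ga$ becomes $\hbar^{-d_1}d\tilde\ga$. So masses are unchanged, and for $\om\subset\Omega$,
\begin{equation}\label{eq:scale}
\|F_\om\|_q^q=\theta^{-d_1b}\|\tilde F_\om\|_q^q .
\end{equation}
On bounded sets, all derivatives of $\tilde\sfp$ are bounded uniformly in $\Omega$, and the rescaled flow is uniformly bi-Lipschitz. By Taylor's formula and \eqref{eq:curv}, for bounded $z$ and $\eta$,
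\begin{equation}\label{eq:quad}
\tilde\sfp(z,\eta)=-\tfrac12|A(s)\eta|^2+l_z(\eta)+O(N^{-2}),
\end{equation}
where $l_z$ is affine with bounded coefficients and the error is measured in $C^1_\eta$.

\begin{proposition}\label{prop:step}
If $\hbar\le\delta^{10}$, then
\[
\|\tilde F_\Omega\|_q^q\lc N^{kb+\eps}\sum_\om\|\tilde F_\om\|_q^q+h^{-C\eps}\hbar^{1-d_1b}\fm(\Omega)^{1+b},
\]
where $\om$ runs over the dyadic subcubes of $\Omega$ of side $\theta/N$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:beam}, given Proposition~\ref{prop:step}]
Split $\cR$ into $O(N^C)$ cubes of side $N^{-2}$. Iterate the proposition until $\hbar>\delta^{10}$, which takes $O(\eps^{-2})$ steps. At the last scale $\hbar\le1$, and $\tilde F_\Omega$ is supported in a set of measure $O(N^C)$. The rescaled form of \eqref{eq:sup} then bounds $\|\tilde F_\Omega\|_q^q$ by the second term of the proposition alone. Using \eqref{eq:scale}, we obtain
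\[
\|F_\cR\|_q^q\lc h^{-C\eps}h^{1-d_1b}\sum_\theta\theta^{-kb}\,\theta^{d_1b-2}\sum_{\Omega\text{ of side }\theta}\fm(\Omega)^{1+b}.
\]
All scales satisfy $\theta\ge\sqrt h$, so the inner sum is $O((\Delta\theta^{d_1})^b\,\fm(\cR))$. The total exponent of $\theta$ is $(2d_1-k)b-2$, which is nonnegative by \eqref{eq:b}.
\end{proof}

Until the end of Section~\ref{sec:ML} we work in the rescaled coordinates and drop the tildes. Thus $\Omega$ has side $1$, the cubes $\om$ have side $1/N$, and $\hbar\le\delta^{10}$. The \emph{spectrum} of a function is the support of its Fourier transform with respect to $e^{iz\cdot\zeta/\hbar}$. The parameters $N$ and $\delta$, and the meaning of ``negligible'', are unchanged.

\subsection{Beams on small cubes}
For a cube $Q$ with centre $z_Q=(s_Q,y_Q)$, let $\chi_Q$ be a bump function that equals $1$ on $Q$ and is supported in $2Q$. Put
\[
\zeta_{\ga,Q}=\big(\sfp(z_Q,\eta_\ga(s_Q)),\,\eta_\ga(s_Q)\big).
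\]

\begin{lemma}\label{lem:plane}
Let $Q$ have side $r$, with $\hbar\le r\lc\sqrt\hbar$. Then $\chi_Q\Phi_\ga=\Phi_{\ga,Q}+O(h^Mc_\ga)$ in $L^2\cap L^\infty$, where the spectrum of $\Phi_{\ga,Q}(\cdot)(\tau)$ lies within $N\hbar/r$ of $\tau\zeta_{\ga,Q}$. Moreover $\Phi_{\ga,Q}=0$ unless $|y_\ga(s_Q)-y_Q|\lc N\sqrt\hbar$.
\end{lemma}

\begin{proof}
If $\chi_Q\Phi_\ga\ne0$, then $|y-y_\ga(s)|\lc N\sqrt\hbar$ on $2Q$. By \eqref{eq:psi}, on $2Q$ we have
\[
\nabla\psi_\ga=\zeta_{\ga,Q}+O(r+N^2\hbar)=\zeta_{\ga,Q}+O(\hbar/r).
\]
The higher derivatives of $\psi_\ga$ are bounded. So the derivatives of order $j$ of $e^{-i\tau\zeta_{\ga,Q}\cdot z/\hbar}\chi_Q\Phi_\ga$ have norm $O(r^{-j}\hbar^{-d_1/4}c_\ga)$ in $\cH$. A smooth truncation of the spectrum at radius $N\hbar/r$ therefore changes this function by a negligible amount.
\end{proof}

Tile $\R^d$ by cubes $B$ of side $N^3\hbar$, and fix one on which $F_\Omega\ne0$. Call $\om$ \emph{significant} if
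\[
\|F_\om\|_{L^q(B)}\ge N^{-2d_1}\max_{\om'}\|F_{\om'}\|_{L^q(B)} .
\]
The remaining $\om$ together contribute at most this maximum to $\|F_\Omega\|_{L^q(B)}$. For each significant $\om$ pick a ray $\ga_\om\in\om\cap\cR$, and put
\[
\eta_\om=\eta_{\ga_\om}(s_B),\qquad A=A(s_B),\qquad w_\om=A\eta_\om\in\R^{d_1-1}.
\]
We have $|y_{\ga_\om}(s_B)-y_B|\lc1/N$, and the flow is bi-Lipschitz. Hence
\begin{equation}\label{eq:sep}
\text{each ball of radius $1/N$ contains $\eta_\om$ for only $O(1)$ significant $\om$.}
\end{equation}
Let $C_0$ be a large constant. Call $B$ \emph{narrow} if all these $w_\om$ lie within $C_0/N$ of one affine subspace of dimension $k-2$. Otherwise call $B$ \emph{broad}.

\subsection{Narrow cubes}
By Lemma~\ref{lem:plane} and \eqref{eq:quad}, $\chi_BF_\om$ agrees, up to $O(h^M\fm(\Omega)^{1/2})$, with a function $G_\om$ whose spectrum lies in
\[
|\eta-\eta_\om|\lc N^{-1},\qquad\big|\xi_1+\tfrac12|A\eta|^2-l_{z_B}(\eta)\big|\lc N^{-2}.
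\]
This set does not depend on $\tau$, because $|\tau-1|\le N^{-2}$. Make an affine change of frequency variables, with bounded distortion, that replaces $\eta$ by
\[
(w',w'',\varkappa)\in\R^{k-2}\times\R^{d_1+1-k}\times\R .
\]
Here $(w',w'')$ are orthonormal affine coordinates for $A\eta$ in which the subspace is $\{w''=0\}$, and $\varkappa$ is a coordinate along $\ker A$. After absorbing affine terms into $\xi_1$, the spectra lie in $|\xi_1+\frac12|w'|^2|\lc N^{-2}$.

Group the $\om$ by the cube of side $1/N$ that contains $w'_\om$. There are $O(N^{k-2})$ groups. For $k\ge3$ we use the theorem of Bourgain and Demeter \cite{BD} in the following form. Let functions $g_j$ on $\R^{k-1}$ have Fourier support in the $O(N^{-2})$-neighbourhood of a bounded part of the paraboloid, above boundedly overlapping cubes of side $O(1/N)$. Then for $2\le q\le\frac{2k}{k-2}$,
\[
\Big\|\sum_jg_j\Big\|_q\lc N^{\eps/q}\Big(\sum_j\|g_j\|_q^2\Big)^{\frac12}.
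\]
Our $q$ is admissible by \eqref{eq:b}. H\"older's inequality gives $\|\sum g_j\|_q^q\lc N^{(k-2)b+\eps}\sum\|g_j\|_q^q$. This form extends to additional variables by Fubini's theorem, and to $\cH$-valued functions by Khintchine's inequality.

By \eqref{eq:sep}, each group has $O(N)$ members, and their spectra project to boundedly overlapping $\varkappa$-intervals of length $O(1/N)$. Separating them costs $N^{q-2}=N^{2b}$ in the $q$th power of the norm. This follows by interpolating orthogonality in $L^2$ with the triangle inequality in $L^\infty$. Altogether,
\[
\|F_\Omega\|_{L^q(B)}^q\lc N^{kb+\eps}\sum_\om\|\chi_BF_\om\|_q^q+h^M\fm(\Omega)^{1+b}.
\]
The sum over narrow $B$ is bounded as required in Proposition~\ref{prop:step}.

\subsection{Broad cubes}
Choose significant $\om_1,\dots,\om_k$ so that the simplex with vertices $w_{\om_i}$ has maximal $(k-1)$-dimensional volume. By maximality, no $w_\om$ is farther from the span of a face than the opposite vertex is. As $B$ is broad, all altitudes of the simplex exceed $C_0/N$. So the matrix with rows $(1,w_{\om_i})$ has least singular value $\gtrsim C_0/N$.

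By \eqref{eq:quad}, for $\ga_i\in\om_i\cap\cR$ and $|s-s_B|\le1/N$,
\[
\dot y_{\ga_i}(s)=A^{\mathsf T}w_{\om_i}-\nabla l_{z_B}+O(1/N).
\]
The error does not depend on $C_0$, and $A^{\mathsf T}$ is bounded below. If $C_0$ is large, the vectors $v_i=(1,\dot y_{\ga_i}(s))$ therefore satisfy
\begin{equation}\label{eq:trans}
|v_1\wedge\dots\wedge v_k|\ge N^{-k}.
\end{equation}
Since the $\om_i$ are significant, $\|F_\Omega\|_{L^q(B)}\le N^C\prod_i\|F_{\om_i}\|_{L^q(B)}^{1/k}$.

Divide each $\om_i$ into cubes $\om_i'$ of side $\delta$, and the $s$-axis into intervals $I'$ of length $\delta$. There are $O(\delta^{-C})$ tuples $(\om_1',\dots,\om_k',I')$. For each tuple that arises from a broad $B$ with $s_B\in I'$, there are bounded vectors $v_i$ with first coordinate $1$ that satisfy \eqref{eq:trans} and
\begin{equation}\label{eq:dir}
|(1,\dot y_\ga(s))-v_i|\lc\delta\qquad\text{for }\ga\in\om_i'\cap\cR,\ s\in3I'.
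\end{equation}
Put $e_k=\frac{d-k}{k-1}$. We prove the following bound in Section~\ref{sec:ML}.

\begin{proposition}\label{prop:ML}
Under \eqref{eq:trans} and \eqref{eq:dir},
\[
\sum_{B:\,s_B\in I'}|B|\prod_{i=1}^k\sup_B|F_{\om_i'}|^{\frac2{k-1}}\lc h^{-C\eps}\hbar^{-e_k}\fm(\Omega)^{\frac k{k-1}} .
\]
\end{proposition}

Since $b\ge\frac1{k-1}$, the rescaled form of \eqref{eq:sup} allows us to raise the exponent $\frac2{k-1}$ to $\frac qk$. The cost is $(N^C\hbar^{-d_1}\fm(\Omega))^{b-\frac1{k-1}}$. As $e_k=\frac{d_1}{k-1}-1$, the broad cubes contribute at most $h^{-C\eps}\hbar^{1-d_1b}\fm(\Omega)^{1+b}$. This proves Proposition~\ref{prop:step}.

\section{The multilinear estimate}\label{sec:ML}

Fix an even function $w(z)\sim\jp z^{-10d}$ whose Fourier transform is supported in the unit ball, and let $w_r=r^{-d}w(\cdot/r)$. Define
\[
\cM_{v,R}\,g(z)=\int g(z-tv)\,\jp{t/R}^{-10d}\,\frac{dt}R .
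\]

\begin{lemma}\label{lem:LW}
Let $0<r\le R$, let $\fn_1,\dots,\fn_k$ be finite positive measures, and put $g_i=\fn_i*w_r$. If $g_i\lc\cM_{v_i,R}\,g_i$ for all $i$, then
\[
\int\prod_{i=1}^kg_i^{\frac1{k-1}}\lc N^C\Big(\frac Rr\Big)^{e_k}\int\prod_{i=1}^k(\fn_i*w_R)^{\frac1{k-1}} .
\]
\end{lemma}

\begin{proof}
Fix $z_0$ and put $\tilde g_i=g_i\,w((\cdot-z_0)/R)$. For $|z-z_0|\le R$ we have $g_i(z)\lc R^{-1}\int\tilde g_i(z-tv_i)\,dt$. Let $V$ be the span of the $v_i$, and put $\mathsf g_i(z'')=\int_V\tilde g_i(z'+z'')\,dz'$ for $z''\in V^\perp$. The Loomis--Whitney inequality in $V$ and \eqref{eq:trans} give
\[
\int_{|z-z_0|\le R}\prod_ig_i^{\frac1{k-1}}\lc N^CR^{-\frac k{k-1}}\int_{V^\perp}\prod_i\mathsf g_i^{\frac1{k-1}} .
\]
Each $\mathsf g_i$ varies by a bounded factor on balls of radius $r$, so $\|\mathsf g_i\|_\infty\lc r^{k-d}\|\mathsf g_i\|_1$. By H\"older's inequality, the last integral is $O(r^{-e_k}\prod_i\|\mathsf g_i\|_1^{1/(k-1)})$. Also $\|\mathsf g_i\|_1\lc R^d\,\fn_i*w_R(z_0)$. The left side is therefore at most a constant times
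\[
N^CR^d(R/r)^{e_k}\prod_i\big(\fn_i*w_R(z_0)\big)^{\frac1{k-1}}.
\]
Integrate in $z_0$.
\end{proof}

We will iterate this lemma $O(1/\eps)$ times. The accumulated constant is $N^{C/\eps}\lc h^{-C\eps}$.

\begin{proof}[Proof of Proposition~\ref{prop:ML}]
\emph{Scales below $\sqrt\hbar$.} Group the cubes $B$ into cubes $Q$ of side $\sim\sqrt\hbar$. On a given $Q$, Lemma~\ref{lem:plane} lets us replace $F_{\om_i'}$, with negligible error, by
\[
G_i=\int_{\om_i'\cap\cR}\Phi_{\ga,Q}\,\hbar^{-d_1}d\ga.
\]
The relevant points $\eta_\ga(s_Q)$ lie in a ball of radius $O(\delta)$. On that ball, the normal $(1,-\sfp_\eta(z_Q,\eta))$ to the graph of $\sfp(z_Q,\cdot)$ is $v_i+O(\delta)$, by \eqref{eq:dir}. So for each fixed $\tau$, any two points $\zeta,\zeta'$ in the spectrum of $G_i(\cdot)(\tau)$ satisfy
\begin{equation}\label{eq:flat}
|v_i\cdot(\zeta-\zeta')|\lc\delta|\zeta-\zeta'|+N\sqrt\hbar .
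\end{equation}

For $r=\hbar\delta^{-j}$, $j\ge0$, let $G_{i,\Box}$ be the Fourier restrictions of $G_i$ to the dyadic cubes $\Box$ of side $\hbar/r$. Put $\fn_{i,r}=\sum_\Box|G_{i,\Box}|^2$ and $g_{i,r}=\fn_{i,r}*w_r$. Since $G_i$ has bounded spectrum,
\[
\sup_B|G_i|^2\lc N^C\inf_Bg_{i,\hbar}.
\]
Let $r\le\delta\sqrt\hbar/N$. By \eqref{eq:flat}, the restriction of $G_{i,\Box}(\cdot)(\tau)$ to a line in direction $v_i$ has ordinary Fourier support in an interval of length $O(\delta/r)$. Hence
\[
|G_{i,\Box}(\cdot)(\tau)|^2\lc\cM_{v_i,r/\delta}|G_{i,\Box}(\cdot)(\tau)|^2.
\]
Integrating in $\tau$, summing over $\Box$ and convolving with $w_r$, we get $g_{i,r}\lc\cM_{v_i,r/\delta}\,g_{i,r}$. Moreover $\fn_{i,r}*w_{r/\delta}\lc g_{i,r/\delta}$, by orthogonality and the support of $\widehat w$.

We may thus iterate Lemma~\ref{lem:LW} from $r=\hbar$ to the first scale $r_1>\delta\sqrt\hbar/N$. At that scale, use H\"older's inequality and the bound $\|g_{i,r_1}\|_{k/(k-1)}\lc r_1^{-d/k}\|G_i\|_2^2$. This gives
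\begin{equation}\label{eq:onQ}
\sum_{B\subset Q}|B|\prod_i\sup_B|G_i|^{\frac2{k-1}}\lc h^{-C\eps}\hbar^{-\frac{e_k}2}|Q|\prod_i\big(|Q|^{-1}\|G_i\|_2^2\big)^{\frac1{k-1}} .
\end{equation}

\emph{Scales above $\sqrt\hbar$.} For $\ga\in\om_i'\cap\cR$, extend the curve $(s,y_\ga(s))$, $s\in3I'$, by segments in direction $v_i$ to a parameter interval of length $2$. Let $\fn_\ga$ be the measure $ds$ on the extended curve, and put
\[
\fn_i=\int_{\om_i'\cap\cR}c_\ga^2\,\fn_\ga\,\hbar^{-d_1}d\ga .
\]
For fixed $\tau$ and $\zeta$, the rays for which $\zeta$ is in the spectrum of $\Phi_{\ga,Q}(\cdot)(\tau)$ have $(y_\ga,\eta_\ga)(s_Q)$ in a ball of radius $O(N\sqrt\hbar)$. They have measure $O(N^C)$ with respect to $\hbar^{-d_1}d\ga$. By Plancherel and Cauchy--Schwarz,
\[
|Q|^{-1}\|G_i\|_2^2\lc N^C\hbar^{-\frac{d_1}2}\int_{\{\ga\in\om_i':\ \Phi_{\ga,Q}\ne0\}}c_\ga^2\,\frac{d\ga}{\hbar^{d_1}}\lc N^C\inf_Q\,\fn_i*w_{\sqrt\hbar}.
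\]
So the sum of \eqref{eq:onQ} over $Q$ is at most $h^{-C\eps}\hbar^{-e_k/2}\int\prod_i(\fn_i*w_{\sqrt\hbar})^{1/(k-1)}$.

Let $r\le R\le\min\{r/\delta,1\}$. By \eqref{eq:dir}, changing the parameter by $t$, with $|t|\le R$, moves a point of an extended curve by $tv_i+O(r)$. From each point, at least half of these $t$ keep the parameter in its interval. It follows that $\fn_i*w_r\lc\cM_{v_i,R}(\fn_i*w_r)$. Iterating Lemma~\ref{lem:LW} from $r=\sqrt\hbar$ to $1$ costs another factor $h^{-C\eps}\hbar^{-e_k/2}$. Finally, H\"older's and Young's inequalities give $\int\prod_i(\fn_i*w)^{1/(k-1)}\lc\fm(\Omega)^{k/(k-1)}$.
\end{proof}

The proofs of Theorems~\ref{thm:beam}, \ref{thm:square} and~\ref{thm:mult} are now complete.

\section{The necessary condition}\label{sec:nec}

By duality we may assume $p=q\ge2$. Let $a,\chi,\vartheta\in\Coi(\R)$ be nonnegative, with $a(1)$, $\chi(0)$ and $\vartheta(0)$ positive. Let $a$ be supported very close to $1$, and $\chi$, $\vartheta$ very close to $0$. For large $R$, put
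\[
m_1(\sigma)=\int a(t)e^{iRt(1-\sigma)}dt,\qquad m_R(\sigma)=\overline{m_1(\sigma)}\,\vartheta(R(\sigma-1)).
\]
Thus $m_R=m_0(R(\cdot-1))$ for a fixed $m_0\in\Coi$.

\begin{proposition}\label{prop:lower}
$\|m_R(L)\|_{q\to q}\gtrsim R^{\frac{d+2}3(\frac12-\frac1q)-\frac16}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:nec}]
For $m(\tau)=m_R(\tau^2)$, the right side of \eqref{eq:mult} is $O(R^{\alpha-1/2})$. This gives the first assertion. For the second, use the Weyl fractional derivative to write
\[
m_R(\sigma)=\frac1{\Gamma(\nu+1)}\int(s-\sigma)_+^\nu\,m_R^{(\nu+1)}(s)\,ds .
\]
The function $m_R^{(\nu+1)}$ vanishes for $s>2$ and has $L^1$ norm $O(R^\nu)$. By dilation invariance, $\|m_R(L)\|_{q\to q}\lc R^\nu\|(1-L)_+^\nu\|_{q\to q}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We use the following standard formulas \cite{Th}. The kernel of $G(L,U)$ satisfies
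\[
K(x,u)=\int G(\sigma,\mu)\,e^{i\mu u}\varphi_{\sigma,\mu}(|x|)\,d\mathcal P,\qquad\|K\|_2^2=\int|G|^2d\mathcal P .
\]
On the rays $\sigma=(2j+n)|\mu|$, the Plancherel measure is
\[
d\mathcal P=(2\pi)^{-n-1}\tbinom{j+n-1}{j}|\mu|^nd\mu\sim\jp j^{-2}\sigma^nd\sigma .
\]
The function $\varphi_{\sigma,\mu}$ is the smooth radial solution of $-\Delta_x\varphi+\frac14\mu^2|x|^2\varphi=\sigma\varphi$ with $\varphi(0)=1$.

Let $f$ be the kernel of $m_1(L)\chi(RU)$. On the support of $\chi(R\mu)$, the rays with $j\le R$ have $\sigma\le\frac12$, and there $m_1$ is rapidly decreasing in $R$. Each other ray contributes $O(j^{-2}R^{-1})$ to $\|f\|_2^2$. Hence $\|f\|_2\lc R^{-1}$.

Mehler's formula for $e^{-itL}$ at fixed central frequency gives
\[
f(Rx,R^2u)=c_nR^{-n-1}\iint a(t)\chi(\mu)\Big(\frac{\mu}{\sin t\mu}\Big)^ne^{iR\Psi}\,dt\,d\mu,
\]
with $\Psi=t+\frac14|x|^2\mu\cot(t\mu)+\mu u$. If $|x|\notin[1,4]$, then $|\partial_t\Psi|\gtrsim1+|x|^2$, and we integrate by parts. If $|x|\in[1,4]$, use the expansion $\mu\cot(t\mu)=t^{-1}-\frac13t\mu^2+O(\mu^4)$. It shows that the Hessian of $\Psi$ in $(t,\mu)$ is close to $\frac14|x|^2\operatorname{diag}(2,-\frac23)$, so stationary phase applies. In both cases the integral is $O(R^{-1})$. Thus $\|f\|_\infty\lc R^{-n-2}$, and by interpolation
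\begin{equation}\label{eq:fq}
\|f\|_q\lc R^{-n-2+\frac{2n+2}q}.
\end{equation}

The function $K=m_R(L)f$ is the kernel of $G(L,U)$, where
\[
G=|m_1(\sigma)|^2\,\vartheta(R(\sigma-1))\,\chi(R\mu)\ge0 .
\]
Summing over the rays with $j\ge CR$ gives $K(0)=\int G\,d\mathcal P\gtrsim R^{-2}$. On $\supp G$ we have $|\sigma-1|\le1/R$ and $|\mu|\le1/R$. The function $v_{\sigma,\mu}(r)=r^{n-1/2}\varphi_{\sigma,\mu}(r)$ solves
\[
v''+\Big(1-\frac{(2n-1)(2n-3)}{4r^2}\Big)v=\Big(1-\sigma+\frac{\mu^2r^2}4\Big)v .
\]
For $(\sigma,\mu)=(1,0)$ this is Bessel's equation. Its fundamental matrix and the inverse of that matrix are bounded on $[1,\infty)$. Moreover $v_{1,0}(r)=C_n\cos(r-r_n)+o(1)$ with $C_n\ne0$.

Let $c_1>0$ be small. The coefficient on the right has $L^1$ norm $O(c_1^3+R^{-1/3})$ on $[1,c_1R^{2/3}]$. The Cauchy data of $v_{\sigma,\mu}$ and $v_{1,0}$ at $r=1$ differ by $O(1/R)$. By Gronwall's inequality, $|v_{\sigma,\mu}-v_{1,0}|\lc c_1^3+R^{-1/3}$ on that interval. For $|u|\le c_1R$ we also have $e^{i\mu u}=1+O(c_1)$. Since $G\ge0$, it follows that
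\[
K(x,u)=K(0)\,|x|^{\frac12-n}\big(v_{1,0}(|x|)+O(c_1+R^{-\frac13})\big)
\]
for $1\le|x|\le c_1R^{2/3}$ and $|u|\le c_1R$. Fix $c_1$ small and let $R$ be large. Then $|K|\gtrsim R^{-2-\frac{2n-1}3}$ on a set of measure $\gtrsim R^{\frac{4n}3+1}$. With \eqref{eq:fq} this gives
\[
\frac{\|m_R(L)f\|_q}{\|f\|_q}\gtrsim R^{\frac{n+1}3-\frac{2n+3}{3q}}=R^{\frac{d+2}3(\frac12-\frac1q)-\frac16}.\qedhere
\]
\end{proof}

\end{document}
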